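\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Sharp gradient estimates for degenerate models]{Sharp gradient estimates for degenerate models: a dimension-free range for the $C^{p'}$ conjecture and a universal planar estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $C^{p'}$ regularity conjecture in every dimension for $2<p\le 9/4$: if $\Delta_pu$ is bounded, then $u\in C^{1,\frac1{p-1}}_{\rm loc}$. This appears to be the first range of exponents that does not depend on the dimension. In the plane we prove the optimal H\"older gradient estimate, with an absolute constant, for all equations
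$$
\Delta u+\big(\kk(|Du|)-1\big)\Delta^N_\infty u=0,\qquad 1\le\kk\le q-1 .
$$
In particular, a single $C^{1,1/3}$ estimate holds for the whole family. We deduce the interior estimate for planar $p$-harmonic functions at the Iwaniec--Manfredi exponent itself, for every $1<p<\infty$. The first proof rests on a Gaussian monotonicity formula and the second on a degree argument. We apply both results to models with non-homogeneous degeneracy.

\bigskip
\noindent\textbf{Keywords:} $p$-Laplacian, $C^{p'}$ conjecture, sharp H\"older gradient estimates.

\noindent\textbf{MSC (2020):} 35B65, 35J70, 35J92, 30C62.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the optimal $C^{1,\beta}_{\rm loc}$ regularity for degenerate equations modelled on
\begin{equation}\label{pP}
\Delta_pu=|Du|^{p-2}\big(\Delta u+(p-2)\Delta^N_\infty u\big)=f\quad\text{in } B_1\subset\R^N,
\end{equation}
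where $N\ge2$, $f\in L^\infty(B_1)$, and $\Delta^N_\infty u=|Du|^{-2}D^2u\,Du\cdot Du$ is the normalized infinity Laplacian.

Two exponents compete in such problems. One is dictated by the scaling of the source term; for \eqref{pP} with $p>2$ it is $\frac1{p-1}$. The other is the best exponent for the homogeneous equation. Geometric tangential methods reach the first whenever it lies below the second, as da Silva and Ricarte \cite{dSR} showed for operators with non-homogeneous degeneracy. They give no information on the second. The \emph{$C^{p'}$ conjecture} asserts that solutions of \eqref{pP} are locally $C^{1,\frac1{p-1}}$ for every $p>2$. It is equivalent to the statement that the second exponent is strictly the larger one \cite{ATU18,MWZ2}. Our subject is this second exponent.

\subsection{Statement of the main results}

\begin{theorem}[{\bf The $C^{p'}$ conjecture for $p\le 9/4$}]\label{main1}
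Let $N\ge2$ and $2<p\le\frac94$, and set
$$
\sigma_p:=1-\tfrac{79}{100}(p-2)>\tfrac1{p-1}.
$$
\begin{enumerate}
\item[(i)] If $h$ is $p$-harmonic in $B_1$ and $0<\beta<\sigma_p$, then
$$[Dh]_{C^{0,\beta}(B_{1/2})}\le C(N,p,\beta)\|h\|_{L^\infty(B_1)}.$$
\item[(ii)] Every bounded weak solution of \eqref{pP} satisfies
$$
\|u\|_{C^{1,\frac1{p-1}}(B_{1/2})}\le C(N,p)\Big(\|u\|_{L^\infty(B_1)}+\|f\|_{L^\infty(B_1)}^{\frac1{p-1}}\Big).
$$
\end{enumerate}
\end{theorem}

In the plane we obtain the sharp homogeneous estimate, and the degeneracy law need not be a power. For $q>1$ let
\begin{equation}\label{gamma}
\gamma_q:=\frac{q+\sqrt{q^2+12q-12}}{6(q-1)}
\end{equation}
be the positive root of $3(q-1)\gamma^2-q\gamma-1=0$. As $q$ goes from $2$ to $\infty$, it decreases from $1$ to $\gamma_\infty:=\frac13$.

\begin{theorem}[{\bf Universal planar estimate}]\label{main2}
There is an absolute constant $C_0$ with the following property. Let $2\le q<\infty$ and let $\kk:(0,\infty)\to[1,q-1]$ be continuous. Let $B_1\subset\R^2$, and let $u\in C^1(B_1)\cap W^{2,2}_{\rm loc}(\{Du\ne0\})$ satisfy
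\begin{equation}\label{iso}
\Delta u+\big(\kk(|Du|)-1\big)\Delta_\infty^Nu=0\quad\text{a.e. in }\{Du\neq0\}.
\end{equation}
Then
\begin{equation}\label{univ}
\|Du\|_{L^\infty(B_{1/2})}+[Du]_{C^{0,\gamma_q}(B_{1/2})}\le C_0\|u\|_{L^\infty(B_1)}.
\end{equation}
\end{theorem}

The constant depends neither on $q$ nor on $\kk$. Since $\gamma_q>\frac13$, all these equations obey the same $C^{1,1/3}$ estimate.

\begin{corollary}[{\bf Endpoint estimates for planar $p$-harmonic functions}]\label{cor1}
Let $u$ be $p$-harmonic in $B_1\subset\R^2$.
\begin{enumerate}
\item[(i)] If $2\le p\le\infty$, then \eqref{univ} holds with $q=p$.
\item[(ii)] If $1<p<2$ and $\ell$ is the integer with $\ell<\gamma_p\le\ell+1$, then
$$\|Du\|_{C^{\ell,\gamma_p-\ell}(B_{1/2})}\le C(p)\|u\|_{L^\infty(B_1)}.$$
\end{enumerate}
\end{corollary}

We do not prove the full $C^{p'}$ conjecture: for $N\ge3$ our results do not cover $p>9/4$.

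\subsection{Motivation and earlier work}

Ara\'ujo, Teixeira and Urbano proved the conjecture for $N=2$ in \cite{ATU17}, and reduced it to a homogeneous estimate in \cite{ATU18}. For $N\ge3$, Lee and Lee \cite{LL} proved it for $2<p<2+\ep_N$. Their $\ep_N$ comes from a compactness argument, is not explicit, and depends on the dimension. Oh \cite{Oh1} showed that $\gamma_p$ is the optimal homogeneous exponent on an interval of the same kind. Ma, Wang and Zhu proved the conjecture for $p\ge p_0(N)$ in \cite{MWZ1}, and showed in \cite{MWZ2} that it holds on an open set of exponents. The axially symmetric case is treated in \cite{Oh2}.

For fixed $N$ and $p\to2$, the exponents of \cite{LL,Oh1} are better than $\sigma_p$. What Theorem \ref{main1} adds is an explicit interval valid in all dimensions at once. The works above leave open whether any single $p>2$ has this property.

In the plane, Iwaniec and Manfredi \cite{IM} identified the optimal exponent \eqref{gamma} by the hodograph method. Their theorem is qualitative. Interior estimates at every smaller exponent were obtained in \cite{STU} for $p>2$ and in \cite{MSTU} for $p<2$. The endpoint was raised as a question in \cite[Remark 1.2]{MSTU}, and was reached in \cite{Oh1} for $p$ close to $2$. Corollary \ref{cor1} settles it for all $p$. For $p=\infty$, a $C^{1,\alpha}$ estimate is due to Evans and Savin \cite{ES}; for the exponent $\frac13$ and the fine structure of solutions see Xu \cite{Xu}. In that case we claim only a short proof, which is uniform in $p$.

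\subsection{Strategy and main difficulties}

For Theorem \ref{main1} we follow the Gaussian variance of $Dh$ across scales, in the spirit of the weighted estimates of Cordes \cite{Co} and of Poon's frequency function \cite{Po}. Gaussian inequalities have constants independent of $N$. However, using only $|\Delta h|\le(p-2)|D^2h|$ one gets the exponent $1-\sqrt2(p-2)$, which is always below $\frac1{p-1}$. So one must use that the coefficients depend on $\nu=Dh/|Dh|$, although $D\nu$ is singular on the critical set. We exploit the fact that the derivative of $\nu$ \emph{along the field $Dh$} is bounded by $|D^2h|$. This gives Lemma \ref{key}, a counterpart for arbitrary functions of the estimate that Lee and Lee \cite{LL} proved for harmonic quadratics.

For Theorem \ref{main2} we take separated solutions $U$ of the linear hodograph equation, as in \cite{IM}, but we never invert $Du$. We observe instead that
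$$x\longmapsto x-DU(Du(x))$$
is quasiregular. If $U$ is small, this map has degree one, so it is injective. Injectivity for all small $U$ in a two-dimensional family is exactly a modulus of continuity for $Du$. Comparison with a family of models through an index count is an old idea of Hopf and Alexandrov; see \cite{GM}.

Section \ref{sec2} contains the lemmas and Section \ref{sec3} the proofs of the main results. Section \ref{sec4} gives applications, and Section \ref{sec5} discusses sharpness.

\section{Auxiliary lemmas}\label{sec2}

\subsection{Known results}
We use the following facts.

\begin{enumerate}
\item[(F1)] (\cite{DiB,To}) Let $1<p<\infty$ and let $h$ be $p$-harmonic in $B_1$. There is $\alpha_0(N,p)>0$ such that $\|h\|_{C^{1,\alpha_0}(B_r)}\le C(N,p,r)\|h\|_{L^\infty(B_1)}$ for $r<1$. Moreover $\sup_{B_{r/2}}|Dh|^2\le Cr^{-N}\int_{B_r}|Dh|^2$. Off its critical set $h$ is smooth and Schauder estimates apply.
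\item[(F2)] (\cite{MW}) If $2<p<3$, then also $\|h\|_{W^{2,2}(B_{3/4})}\le C\|h\|_{L^\infty(B_1)}$.
\item[(F3)] (\cite[Theorem 2]{ATU18}; see also \cite[Proposition 3.2]{MWZ2}) Let $p>2$. If the estimate in Theorem \ref{main1}(i) holds for some $\beta>\frac1{p-1}$, then so does the estimate in Theorem \ref{main1}(ii).
\item[(F4)] (\cite[Chapter 5]{AIM}) A continuous planar map $\Xi\in W^{1,2}_{\rm loc}$ is quasiregular if $\|D\Xi\|_{\rm op}^2\le K\det D\Xi$ a.e. for some constant $K$. Such a map is a holomorphic function of a quasiconformal homeomorphism. Hence, if it is nonconstant, its fibres are discrete and every point has positive local index.
\end{enumerate}

\subsection{A Gaussian monotonicity formula}

In this subsection $\E$ denotes integration against the standard Gaussian measure on $\R^N$, and $\|\cdot\|$ is the corresponding $L^2$ norm. Matrices carry the Frobenius norm. The operator $\mathcal L=x\cdot D-\Delta$ acts as multiplication by $j$ on Hermite polynomials of degree $j$, and $\E[\varphi\,\mathcal L\psi]=\E[D\varphi\cdot D\psi]$. By Bessel's inequality, $|\E[x\varphi]|\le\|\varphi\|$.

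Let $v\in W^{2,2}(\R^N)$ have compact support. For $r>0$ put $v_r(x)=v(rx)/r$ and
$$
\xi=Dv_r,\quad H=D^2v_r,\quad m=\E\xi,\quad A=\E H,\quad B=H-A,
$$
$$
Z=\mathcal Lv_r-m\cdot x,\qquad I=\|\xi-m\|^2 .
$$
All these quantities depend on $r$, and a prime denotes $d/dr$. We set $\nu=\xi/|\xi|$ where $\xi\ne0$, and $\nu=0$ elsewhere.

\begin{lemma}[{\bf Scaling identities}]\label{herm}
The function $Z$ is orthogonal to affine functions, and
\begin{equation}\label{poinc}
I\le|A|^2+\tfrac12\|B\|^2,\qquad \|Z\|^2\le2|A|^2+\tfrac32\|B\|^2,
\end{equation}
\begin{equation}\label{scal}
\tfrac r2I'=\|H\|^2+\E[Z\,\Delta v_r],\qquad rm'=\E[x\,\Delta v_r].
\end{equation}
\end{lemma}

\begin{proof}
Let $v_r=\sum_jw_j$ be the Hermite expansion. Then $w_1=m\cdot x$ and $Z=\sum_{j\ge2}jw_j$. Also
$$
I=\sum_{j\ge2}j\|w_j\|^2,\qquad|A|^2=2\|w_2\|^2,\qquad\|B\|^2=\sum_{j\ge3}j(j-1)\|w_j\|^2 .
$$
For $j\ge3$ we have $j\le\frac12j(j-1)$ and $j^2\le\frac32j(j-1)$, which gives \eqref{poinc}. To get \eqref{scal}, pair the identity $r\partial_rv_r=(\mathcal L-1)v_r+\Delta v_r$ with $Z$ and with $x$.
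\end{proof}

The next inequality uses no equation.

\begin{lemma}[{\bf Key inequality}]\label{key}
Let $a=A\nu\cdot\nu$ and $s=\E[xa]\in\R^N$. Then
$$
\E[Z\,H\nu\cdot\nu]\le0.788\,|A|^2+2.28\,\|B\|^2-0.68\,|s|^2+0.4\,|s||m| .
$$
\end{lemma}

\begin{proof}
Put $b=A\nu-a\nu$, so that $b\cdot\nu=0$ and $b\cdot A\nu=|b|^2$. Set
$$P=\E[aZ],\qquad Q=2\|b\|^2,\qquad \varsigma=\|a-\E a-s\cdot x\|.$$

\emph{Step 1: a pointwise bound.} Let $[\lambda_-,\lambda_+]$ be the smallest interval containing $0$ and the spectrum of $A$, and let $a_0$ be its midpoint. Then
$$
|b|^2+(a-a_0)^2\le\tfrac14(\lambda_+-\lambda_-)^2\le\tfrac12|A|^2 .
$$
Indeed, the left side equals $|A\nu-a_0\nu|^2$ if $|\nu|=1$, and $a_0^2$ if $\nu=0$. The variance of $a$ is $|s|^2+\varsigma^2$, and $Z$ is orthogonal to affine functions. Hence
\begin{equation}\label{PQ}
Q\le|A|^2-2|s|^2-2\varsigma^2,\qquad P\le\varsigma\|Z\| .
\end{equation}

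\emph{Step 2: integration by parts.} For $\delta>0$ let $a_\delta=A\xi\cdot\xi/(|\xi|^2+\delta)$. Then
$$
\E[a_\delta\,\mathcal Lv_r]=\E[\xi\cdot Da_\delta]
=2\,\E\left[\frac{A\xi\cdot H\xi}{|\xi|^2+\delta}-\frac{(A\xi\cdot\xi)(H\xi\cdot\xi)}{(|\xi|^2+\delta)^2}\right].
$$
The last integrand is bounded by $2|A||H|$ and tends to $b\cdot H\nu=|b|^2+b\cdot B\nu$ as $\delta\to0$. Therefore
\begin{equation}\label{ibp}
P+s\cdot m=Q+2\,\E[b\cdot B\nu].
\end{equation}

\emph{Step 3: conclusion.} We have $\E[Z\,H\nu\cdot\nu]=P+\E[Z\,B\nu\cdot\nu]$. Rewrite $\frac25P$ by means of \eqref{ibp} and recall that $\E B=0$. This gives
$$
\E[Z\,H\nu\cdot\nu]=\tfrac35P+\tfrac25Q-\tfrac25s\cdot m+\E[B:M],
$$
where $M=Z\,\nu\otimes\nu+\frac25(\nu\otimes b+b\otimes\nu)-\frac45A$. Expanding the square,
$$
\|M\|^2\le\|Z\|^2+\tfrac{16}{25}|A|^2-\tfrac85P-\tfrac{12}{25}Q .
$$
Since $\E[B:M]\le2\|B\|^2+\frac18\|M\|^2$, we find
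$$
\E[Z\,H\nu\cdot\nu]\le2\|B\|^2+\tfrac18\|Z\|^2+\tfrac2{25}|A|^2+\tfrac25P+\tfrac{17}{50}Q+\tfrac25|s||m| .
$$
Insert \eqref{PQ} and use $\frac25\varsigma\|Z\|-\frac{17}{25}\varsigma^2\le\frac1{17}\|Z\|^2$. The right side is then at most
$$
2\|B\|^2+\tfrac{25}{136}\|Z\|^2+\tfrac{21}{50}|A|^2-\tfrac{17}{25}|s|^2+\tfrac25|s||m| .
$$
The claim follows from \eqref{poinc}, because $\frac{21}{50}+\frac{25}{68}<0.788$ and $2+\frac{75}{272}<2.28$.
\end{proof}

\begin{lemma}[{\bf Decay at a critical point}]\label{crit}
Let $2<p\le\frac94$. Let $h$ be $p$-harmonic in $B_1$, with $|h|\le1$ and $Dh(0)=0$. Then
$$\sup_{B_r}|Dh|\le C_1(N,p)\,r^{\sigma_p}\qquad\text{for }0<r\le\tfrac14.$$
\end{lemma}

\begin{proof}
Write $\ep=p-2\le\frac14$. Let $v=\chi h$, where $\chi\in C_c^\infty(B_{3/4})$ equals $1$ on $B_{1/2}$. By (F2), $\|v\|_{W^{2,2}(\R^N)}\le C$. Since $D^2h=0$ a.e. on $\{Dh=0\}$, the function
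$$g=\Delta v_r+\ep\,H\nu\cdot\nu$$
vanishes a.e. in $B_{1/(2r)}$. Thus $\|g\|^2\le Cr^{2-N}e^{-1/(8r^2)}\le Cr^4$ for $r\le1$.

\emph{Step 1: a rough rate.} By \eqref{poinc}, $\|Z\|\le\sqrt2\|H\|$ and $I\le\|H\|^2$. As $1-\sqrt2\,\ep>\frac35$, \eqref{scal} gives $\frac r2I'\ge\frac35\|H\|^2-Cr^4$. Hence
$$(I/r)'\ge\tfrac15r^{-2}\|H\|^2-Cr^2,$$
and so $\int_0^1r^{-2}\|H\|^2\,dr<\infty$. We also have $r|m'|\le\|H\|+Cr^2$ and $m(0^+)=Dh(0)=0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{mo}
|m(r)|^2=o(r)\quad\text{as }r\to0 .
\end{equation}

\emph{Step 2: the monotone quantity.} Let $J=I-\frac\ep4|m|^2$ and $\frac12\le\sigma\le\sigma_p$. By \eqref{scal},
$$r|m'|\le\ep(|s|+\|B\|)+\|g\|.$$
Combining this with Lemmas \ref{herm} and \ref{key}, we get
\begin{align*}
\tfrac r2J'-\sigma J\ge{}&(1-\sigma-0.788\,\ep)|A|^2+\big(1-\tfrac\sigma2-2.28\,\ep\big)\|B\|^2\\
&+\ep\,\Theta-(\|Z\|+|m|)\|g\|,
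\end{align*}
where, since $\frac\ep4\le\frac1{16}$ and $\frac\sigma4\ge\frac18$, we may take
$$
\Theta=0.68\,|s|^2-0.4625\,|s||m|+\tfrac18|m|^2-\tfrac1{16}|m|\,\|B\| .
$$
Young's inequality gives
$$0.4625\,|s||m|\le0.68\,|s|^2+0.08\,|m|^2,\qquad \tfrac1{16}|m|\|B\|\le0.025\,|m|^2+0.04\,\|B\|^2.$$
So $\Theta\ge0.02|m|^2-0.04\|B\|^2$. Since $\sigma\le1-0.79\,\ep$,
$$
1-\sigma-0.788\,\ep\ge0.002\,\ep,\qquad1-\tfrac\sigma2-2.32\,\ep\ge\tfrac12-1.925\,\ep>0.018 .
$$
Absorbing the term containing $g$, we obtain $c=c(p)>0$ such that
\begin{equation}\label{mono}
\big(r^{-2\sigma}J\big)'\ge r^{-1-2\sigma}\Big(c\,\big(\|H\|^2+|m|^2\big)-Cr^4\Big),\qquad0<r\le1 .
\end{equation}

\emph{Step 3: two choices of $\sigma$.} By \eqref{mo}, $\liminf_{r\to0}J/r\ge0$. Hence \eqref{mono} with $\sigma=\frac12$ gives $J\ge-Cr^4$. Now take $\sigma=\sigma_p$ and integrate \eqref{mono} over $(0,1)$. Using this lower bound, $J(1)\le C$, and $\|\xi\|^2\le\|H\|^2+|m|^2$, we find
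$$
\int_0^1\E|Dv(tx)|^2\,t^{-1-2\sigma_p}\,dt\le C .
$$
For $r\le\frac12$ and $r\le t\le2r$ we have $r^{-N}\int_{B_r}|Dh|^2\le C\,\E|Dv(tx)|^2$. Therefore $r^{-N}\int_{B_r}|Dh|^2\le Cr^{2\sigma_p}$, and (F1) finishes the proof.
\end{proof}

\begin{lemma}[{\bf Decay at an almost critical point}]\label{almost}
Let $2<p\le\frac94$ and $0<\beta<\sigma_p$. There are $\rho,\delta\in(0,\frac14)$, depending only on $N,p,\beta$, with the following property. If $h$ is $p$-harmonic in $B_1$, $|Dh|\le1$ and $|Dh(0)|\le\delta$, then $\sup_{B_\rho}|Dh|\le\rho^\beta$.
\end{lemma}

\begin{proof}
Fix $\rho$ with $C_1\rho^{\sigma_p}\le\frac12\rho^\beta$. If no $\delta$ works, there are counterexamples $h_k$ with $h_k(0)=0$ and $Dh_k(0)\to0$. By (F1), a subsequence converges in $C^1_{\rm loc}(B_1)$. The limit is $p$-harmonic and contradicts Lemma \ref{crit}.
\end{proof}

\subsection{Model solutions in the hodograph plane}

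Let $q$ and $\kk$ be as in Theorem \ref{main2}. Put $\mu_0=1+1/\gamma_q\in[2,4)$ and $\omega=4-\mu_0\in(0,2]$. The equation defining $\gamma_q$ becomes
\begin{equation}\label{mu0}
(q-1)\,\omega=\mu_0(\mu_0-1)\le12 .
\end{equation}
Consider the Riccati equation
$$\rho\mu'=\kk(\rho)(4-\mu)-\mu(\mu-1).$$
Its right side is nonnegative at $\mu=2$ and, by \eqref{mu0}, nonpositive at $\mu=\mu_0$. So $[2,\mu_0]$ is forward invariant. Solving with $\mu(\rho_0)=2$ and letting $\rho_0\to0$ along a subsequence, we obtain a solution $\mu:(0,1]\to[2,\mu_0]$. Define
$$
S(\rho)=\exp\Big(-\int_\rho^1\frac{\mu(t)-1}t\,dt\Big),\qquad T=\mu S,\qquad E=4S-T .
$$
Then
\begin{equation}\label{STE}
(\rho S)'=T,\qquad\rho T'=\kk E,\qquad\omega S\le E\le2S,\qquad\rho^{1/\gamma_q}\le S\le\rho .
\end{equation}

Identify $\R^2$ with $\mathbb C$. For $\lambda=|\lambda|e^{i\theta}$ put
$$U_\lambda(\rho e^{i\phi})=|\lambda|\,\rho S(\rho)\cos(2\phi-\theta).$$
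With $\mathsf a=\frac T2+S$ and $\mathsf b=\frac T2-S$, its gradient is
\begin{equation}\label{DU}
DU_\lambda=\lambda\overline{\mathcal A}+\bar\lambda\,\mathcal B,\qquad
\mathcal A(\rho e^{i\phi})=\mathsf a(\rho)e^{i\phi},\quad\mathcal B(\rho e^{i\phi})=\mathsf b(\rho)e^{3i\phi}.
\end{equation}
By \eqref{STE}, $DU_\lambda$ is Lipschitz on $\overline{B_1}$, is $C^1$ off the origin, and vanishes at the origin. Also $|DU_\lambda|\le4|\lambda|$.

In the polar frame, the diagonal entries of $D^2U_\lambda$ are $T'$ and $-E/\rho$, each multiplied by $|\lambda|\cos(2\phi-\theta)$. Hence
\begin{equation}\label{hodo}
\operatorname{tr}\big(G^{-1}D^2U_\lambda\big)=0,\qquad G(\zeta):=\mathrm{Id}+\big(\kk(|\zeta|)-1\big)\frac{\zeta\otimes\zeta}{|\zeta|^2}.
\end{equation}

\begin{lemma}[{\bf Uniform separation}]\label{sep}
There is an absolute constant $c_0>0$ such that, for all $\zeta_1,\zeta_2\in\overline{B_1}$,
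$$
|\mathcal A(\zeta_1)-\mathcal A(\zeta_2)|-|\mathcal B(\zeta_1)-\mathcal B(\zeta_2)|\ge c_0|\zeta_1-\zeta_2|^{1/\gamma_q}.
$$
\end{lemma}

\begin{proof}
Throughout, $c$ denotes positive absolute constants. Call the two moduli on the left $\mathcal P$ and $\mathcal Q$. By continuity and symmetry we may take $\zeta_j=\rho_je^{i\phi_j}$ distinct, with $0<\rho_2\le\rho_1$. A subscript $j$ means evaluation at $\rho_j$. Put
$$
\tau=1-\frac{\rho_2}{\rho_1},\qquad\varsigma=\Big|\sin\frac{\phi_1-\phi_2}2\Big|,\qquad t=\max\{\tau,\varsigma\}\le1 .
$$
Then $|\zeta_1-\zeta_2|\le3\rho_1t$ and $S_1\ge\rho_1^{1/\gamma_q}$. By Young's inequality, $t^{1/\gamma_q}=t^{3-\omega}\le\omega t+t^3$. So it suffices to prove
\begin{equation}\label{goal}
\mathcal P-\mathcal Q\ge c\,S_1\,(\omega t+t^3).
\end{equation}
Dividing $S$, $T$ and $E$ by $S_1$, we may assume $S_1=1$.

\emph{Step 1: radial increments.} Write $z=\rho/\rho_1\in[1-\tau,1]$. Since $1\le\mu-1\le3$, we have $z^3\le S\le z$, and $S/z$ is nondecreasing. Let $e=S_1-S_2$ and
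$$d=T_1-T_2=\int_{1-\tau}^1\kk E\,\frac{dz}z.$$
From \eqref{mu0} and \eqref{STE},
\begin{equation}\label{de}
\tau\le e\le3\tau,\qquad\frac{\omega\tau}3\le d\le2(q-1)\tau\le\frac{24\tau}\omega .
\end{equation}
Since $T$ is nondecreasing,
$$E=E_2+4(S-S_2)-(T-T_2)\ge4z^2(z-1+\tau)-d.$$
Integrating gives $d\ge\int_{1-\tau}^1E\,dz\ge\tau^2-d$, that is,
\begin{equation}\label{d2}
d\ge\tau^2/2 .
\end{equation}

\emph{Step 2: angular increments.} By the triple angle formula,
$$
\mathcal P^2=\big(\tfrac d2+e\big)^2+4\mathsf a_1\mathsf a_2\varsigma^2,\qquad
\mathcal Q^2=\big(\tfrac d2-e\big)^2+36\,\mathsf b_1\mathsf b_2\varsigma^2\big(1-\tfrac43\varsigma^2\big)^2 .
$$
Here $2S\le\mathsf a\le3S$, $0\le3\mathsf b=\mathsf a-E$, and $(1-\frac43\varsigma^2)^2\le1-\frac89\varsigma^2$. Thus
$$
\mathcal P^2-\mathcal Q^2\ge2de+8\varsigma^2\max\big\{E_2,\tfrac89\mathsf a_2\varsigma^2\big\},\qquad\mathcal Q\le\mathcal P\le d+9t .
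$$
If $\tau\ge\frac12$, then $de\ge\frac1{16}$ by \eqref{d2}, while $\mathcal P\le6$. So \eqref{goal} holds. If $\tau<\frac12$, then $\mathsf a_2\ge\frac14$ and $E_2\ge\frac\omega8$, and we obtain
\begin{equation}\label{ratio}
\mathcal P-\mathcal Q\ge c\,\frac{d\tau+E_2\varsigma^2+\varsigma^4}{d+t}.
\end{equation}

\emph{Step 3: two cases.} Suppose $d\le24t$. By \eqref{de} and \eqref{d2}, the numerator in \eqref{ratio} is at least
$$c(\omega\tau^2+\tau^3+\omega\varsigma^2+\varsigma^4)\ge c(\omega t^2+t^4),$$
which gives \eqref{goal}.

Suppose $d>24t$. Then $E_2=E_1+d-4e\ge d/2$, so \eqref{ratio} gives $\mathcal P-\mathcal Q\ge c(\tau+\varsigma^2)$. Now $\tau+\varsigma^2\ge t^3$, and by \eqref{de} also $\tau\ge\omega d/24\ge\omega t$. Again \eqref{goal} follows.
\end{proof}

\section{Proofs of the main results}\label{sec3}

\begin{proof}[{\bf Proof of Theorem \ref{main1}}]
We have $\frac1{p-1}=1-\frac{p-2}{p-1}\le1-\frac45(p-2)<\sigma_p$. So (ii) follows from (i) and (F3).

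For (i), by (F1), translation and scaling, it suffices to show that
\begin{equation}\label{pt}
|Dh(x)-Dh(0)|\le C|x|^\beta\quad\text{in }B_1
\end{equation}
whenever $|Dh|\le1$ in $B_1$. Take $\rho$ and $\delta$ from Lemma \ref{almost}. Let $k\ge0$ be the least integer with $|Dh(0)|>\delta\rho^{k\beta}$, and let $k=\infty$ if there is none.

Apply Lemma \ref{almost} successively to $h_j(x)=\rho^{-j(1+\beta)}h(\rho^jx)$ for $j<k$. This gives
$$\sup_{B_{\rho^j}}|Dh|\le\rho^{j\beta}\quad\text{for all integers }0\le j\le k.$$
Hence \eqref{pt} holds for $|x|\ge\rho^k$, and for all $x$ if $k=\infty$.

If $k<\infty$, then $|Dh_k|\le1$ in $B_1$ and $|Dh_k(0)|>\delta$. By (F1), $|Dh_k|\ge\delta/2$ in a ball of radius $r_0(N,p,\beta)$ about the origin. Schauder estimates there give $|Dh_k(x)-Dh_k(0)|\le C|x|$ in $B_{r_0/2}$, and hence in $B_1$. For $|x|<\rho^k$ we conclude that
$$|Dh(x)-Dh(0)|\le C\rho^{k(\beta-1)}|x|\le C|x|^\beta. \qedhere$$
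\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main2}}]
The class of equations \eqref{iso} is invariant under translations, dilations and multiplication of $u$ by constants, because these only rescale the argument of $\kk$. In Steps 1--3 we assume $|Du|\le1$ in $B_1$. Write $G=G(Du)$, so that \eqref{iso} says that $G^{1/2}D^2u\,G^{1/2}$ is trace free.

\emph{Step 1: $u\in W^{2,2}_{\rm loc}(B_1)$.} The equation gives $\|D^2u\|_{\rm op}^2\le-(q-1)\det D^2u$ a.e. in $\{Du\ne0\}$. So $F=u_{x_1}-iu_{x_2}$ is quasiregular off its zero set. Extend its Beltrami coefficient by zero, and let $\psi$ be a quasiconformal homeomorphism with that coefficient. Then $F\circ\psi^{-1}$ is continuous, and holomorphic off its zero set. By Rad\'o's theorem it is holomorphic. Hence $F\in W^{1,2}_{\rm loc}(B_1)$.

\emph{Step 2: a family of quasiregular maps.} For $\lambda\in\mathbb C$ define
$$
\Xi_\lambda(x)=x-DU_\lambda(Du(x)).
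$$
This map is continuous and lies in $W^{1,2}_{\rm loc}(B_1)$. On $\{Du=0\}$ it equals the identity, so $D\Xi_\lambda=\mathrm{Id}$ a.e. there. Almost everywhere else,
$$
G^{-1/2}\,D\Xi_\lambda\,G^{1/2}=\mathrm{Id}-\big(G^{-1/2}D^2U_\lambda(Du)\,G^{-1/2}\big)\big(G^{1/2}D^2u\,G^{1/2}\big).
$$
By \eqref{hodo} and \eqref{iso}, both factors in parentheses are symmetric and trace free. Such $2\times2$ matrices are conjugate-linear maps of $\mathbb C$, so their product is complex linear. The right side is therefore multiplication by a complex number $w$. It follows that
$$\det D\Xi_\lambda=|w|^2,\qquad\|D\Xi_\lambda\|_{\rm op}^2\le(q-1)|w|^2.$$
Thus $\Xi_\lambda$ is quasiregular.

\emph{Step 3: injectivity.} Let $|\lambda|\le\frac1{20}$, so that $|\Xi_\lambda(x)-x|\le\frac15$. Let $y\in B_{1/2}$; then $|\Xi_\lambda(y)|<\frac7{10}$. On $\partial B_{9/10}$, the linear homotopy from $\Xi_\lambda$ to the identity has modulus at least $\frac7{10}$. Hence
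$$\deg\big(\Xi_\lambda,B_{9/10},\Xi_\lambda(y)\big)=1.$$
By (F4), $y$ is the only preimage of $\Xi_\lambda(y)$ in $B_{9/10}$.

Now fix $x,y\in B_{1/2}$ with $Du(x)\ne Du(y)$, and consider the real-linear map
$$L(\lambda)=DU_\lambda(Du(x))-DU_\lambda(Du(y)).$$
By \eqref{DU} and Lemma \ref{sep},
$$|L(\lambda)|\ge c_0|\lambda|\,|Du(x)-Du(y)|^{1/\gamma_q}.$$
So $L$ is invertible, and $x-y=L(\lambda)$ for some $\lambda$. This equality says that $\Xi_\lambda(x)=\Xi_\lambda(y)$, which forces $|\lambda|>\frac1{20}$. Therefore
$$
|x-y|\ge\frac{c_0}{20}\,|Du(x)-Du(y)|^{1/\gamma_q}.
$$

\emph{Step 4: the gradient bound.} Since $\gamma_q\le1$, scaling gives an absolute constant $C$ such that
\begin{equation}\label{scaled}
r^{\gamma_q}[Du]_{C^{0,\gamma_q}(B_{r/2}(x))}\le C\|Du\|_{L^\infty(B_r(x))}\quad\text{whenever }B_r(x)\Subset B_1 .
\end{equation}
Let $d_x=\frac78-|x|$ and $K=\sup_{B_{7/8}}d_x|Du(x)|<\infty$. Take $r=d_x/2$ and $0<\theta<\frac12$. Compare $Du(x)$ with difference quotients of step $\theta r$. By \eqref{scaled} and $\gamma_q\ge\frac13$,
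$$
|Du(x)|\le\frac{2\|u\|_{L^\infty(B_1)}}{\theta r}+C\theta^{1/3}\frac Kr .
$$
Hence $K\le4\theta^{-1}\|u\|_{L^\infty(B_1)}+2C\theta^{1/3}K$. A small absolute choice of $\theta$ yields $\|Du\|_{L^\infty(B_{3/4})}\le C\|u\|_{L^\infty(B_1)}$. Together with \eqref{scaled} for $r=\frac14$, this proves \eqref{univ}.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor1}}]
(i) For $p<\infty$, use (F1) and Theorem \ref{main2} with $\kk\equiv p-1$. An infinity harmonic function is, in each $B_R$ with $R<1$, the uniform limit of the $p$-harmonic functions with the same boundary values \cite{Je}. Since $C_0$ is absolute, we may let $p\to\infty$ and then $R\to1$.

(ii) Normalize $\|u\|_{L^\infty(B_1)}=1$. The field $V=|Du|^{p-2}Du$ is divergence free. So it is the rotated gradient of a function, and that function is $p'$-harmonic with $p'=\frac p{p-1}>2$. By (F1) and part (i), $\|V\|_{C^{0,\gamma_{p'}}(B_{3/4})}\le C$. From \eqref{gamma}, $\gamma_{p'}=(p-1)\gamma_p$.

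For $x\in B_{1/2}$ put
$$r_x=c|V(x)|^{1/\gamma_{p'}}=c|Du(x)|^{1/\gamma_p}.$$
Choose $c=c(p)$ so small that $r_x\le\frac14$ and $|V-V(x)|\le\frac12|V(x)|$ in $B_{r_x}(x)$. If $r_x>0$, rescaled Schauder estimates in this ball give
\begin{equation}\label{sch}
|D^{j+1}u|\le C_j\,r_x^{\gamma_p-j}\quad\text{in }B_{r_x/2}(x),\qquad j\ge0 .
\end{equation}
The radius $r_x$ is at most the distance from $x$ to the critical set. By \eqref{sch} and induction on $j\le\ell$, the derivative $D^{j+1}u$ exists and vanishes at critical points.

Now let $x,y\in B_{1/2}$ with $r_y\le r_x$. If $|x-y|<r_x/2$, use \eqref{sch} with $j=\ell+1$. Otherwise use it with $j=\ell$ at both points. In either case
$$|D^{\ell+1}u(x)-D^{\ell+1}u(y)|\le C|x-y|^{\gamma_p-\ell}. \qedhere$$
\end{proof}

\section{Further applications}\label{sec4}

\subsection{The doubly degenerate $p$-Laplacian}

In \cite[Section 5.1]{dSR}, the exponent $\frac1{p-1}$ is obtained for the equation below only in the special situations of \cite{ATU17,ATU18}. For $p\le9/4$ no such hypothesis is needed.

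\begin{corollary}
Let $N\ge2$, $2<p\le\frac94$ and $q\ge p$. Let $\mathfrak a\ge0$ be continuous, and let $f$ be continuous and bounded. Then every bounded viscosity solution of
$$
\big[|Du|^{p-2}+\mathfrak a(x)|Du|^{q-2}\big]\big(\Delta u+(p-2)\Delta_\infty^Nu\big)=f(x,u)\quad\text{in }B_1
$$
satisfies the estimate of Theorem \ref{main1}(ii), with a constant independent of $q$ and $\mathfrak a$.
\end{corollary}

\begin{proof}
The operator equals $(1+\mathfrak a|Du|^{q-p})\Delta_pu$. So $-\|f\|_\infty\le\Delta_pu\le\|f\|_\infty$ in the viscosity sense. By \cite{JJ}, $u\in W^{1,p}_{\rm loc}$ and these inequalities hold weakly. Hence $\Delta_pu\in L^\infty$, and Theorem \ref{main1} applies.
\end{proof}

\subsection{Planar functionals with non-standard growth}

\begin{corollary}
Let $\Phi\in C^1([0,\infty))\cap C^2((0,\infty))$ satisfy $\Phi'(t)>0$ and $1\le t\Phi''(t)/\Phi'(t)\le q-1$ for $t>0$. Then bounded local minimizers of $\int\Phi(|Du|)\,dx$ in $B_1\subset\R^2$ satisfy \eqref{univ}. This applies to $\Phi(t)=t^p+\mathfrak a\,t^q$ with $2\le p\le q$, uniformly in the constant $\mathfrak a\ge0$.
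\end{corollary}

\begin{proof}
Minimizers are $C^1$ by \cite{Li}. Near a noncritical point the Euler--Lagrange equation is uniformly elliptic, so difference quotients give $W^{2,2}$ regularity there. The equation is \eqref{iso} with $\kk=t\Phi''/\Phi'$, and Theorem \ref{main2} applies.
\end{proof}

\section{Some examples and further comments}\label{sec5}

The function $|x|^{p/(p-1)}$ has constant $p$-Laplacian, so the exponent in Theorem \ref{main1}(ii) is optimal. There are planar $p$-harmonic functions homogeneous of degree $1+\gamma_p$ (see \cite{IM}), and $|x_1|^{4/3}-|x_2|^{4/3}$ is infinity harmonic. These examples show that the exponents in Theorem \ref{main2} and Corollary \ref{cor1} are optimal as well.

The exponent $\sigma_p$ is not optimal near $p=2$, by \cite{LL,Oh1}. The restriction $p\le9/4$ comes from our method. The inequality $\sigma_p>\frac1{p-1}$ and the positivity of the coefficient of $\|B\|^2$ in Lemma \ref{crit} both fail shortly beyond that value. The degree argument has no restriction on $p$, but it uses an algebraic property of $2\times2$ matrices for which we know no substitute when $N\ge3$.

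\begin{thebibliography}{99}

\bibitem{ATU17} D.J. Ara\'ujo, E.V. Teixeira and J.M. Urbano, \emph{A proof of the $C^{p'}$-regularity conjecture in the plane}, Adv. Math. 316 (2017), 541--553.

\bibitem{ATU18} D.J. Ara\'ujo, E.V. Teixeira and J.M. Urbano, \emph{Towards the $C^{p'}$-regularity conjecture in higher dimensions}, Int. Math. Res. Not. (2018), no. 20, 6481--6495.

\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton Univ. Press, 2009.

\bibitem{Co} H.O. Cordes, \emph{\"Uber die erste Randwertaufgabe bei quasilinearen Differentialgleichungen zweiter Ordnung in mehr als zwei Variablen}, Math. Ann. 131 (1956), 278--312.

\bibitem{dSR} J.V. da Silva and G.C. Ricarte, \emph{Geometric gradient estimates for fully nonlinear models with non-homogeneous degeneracy and applications}, Calc. Var. Partial Differential Equations 59 (2020).

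\bibitem{DiB} E. DiBenedetto, \emph{$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations}, Nonlinear Anal. 7 (1983), 827--850.

\bibitem{ES} L.C. Evans and O. Savin, \emph{$C^{1,\alpha}$ regularity for infinity harmonic functions in two dimensions}, Calc. Var. Partial Differential Equations 32 (2008), 325--347.

\bibitem{GM} J.A. G\'alvez and P. Mira, \emph{Uniqueness of immersed spheres in three-manifolds}, J. Differential Geom. 116 (2020), 459--480.

\bibitem{IM} T. Iwaniec and J.J. Manfredi, \emph{Regularity of $p$-harmonic functions on the plane}, Rev. Mat. Iberoamericana 5 (1989), 1--19.

\bibitem{Je} R. Jensen, \emph{Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient}, Arch. Rational Mech. Anal. 123 (1993), 51--74.

\bibitem{JJ} V. Julin and P. Juutinen, \emph{A new proof for the equivalence of weak and viscosity solutions for the $p$-Laplace equation}, Comm. Partial Differential Equations 37 (2012), 934--946.

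\bibitem{LL} S.-C. Lee and T. Lee, \emph{The $C^{p'}$-regularity conjecture near $p=2$}, arXiv:2609.09966.

\bibitem{Li} G.M. Lieberman, \emph{The natural generalization of the natural conditions of Ladyzhenskaya and Ural'tseva for elliptic equations}, Comm. Partial Differential Equations 16 (1991), 311--361.

\bibitem{MWZ1} D. Ma, P. Wang and H. Zhu, \emph{The $C^{p'}$-regularity conjecture at large exponents}, arXiv:2612.05326.

\bibitem{MWZ2} D. Ma, P. Wang and H. Zhu, \emph{The $C^{p'}$-regularity conjecture and the strict H\"older exponent gap}, arXiv:2612.14421.

\bibitem{MSTU} J.J. Manfredi, A. Sobral, E.V. Teixeira and J.M. Urbano, \emph{Higher-order estimates for $p$-harmonic functions in the plane}, arXiv:2611.24842.

\bibitem{MW} J.J. Manfredi and A. Weitsman, \emph{On the Fatou theorem for $p$-harmonic functions}, Comm. Partial Differential Equations 13 (1988), 651--668.

\bibitem{Oh1} J. Oh, \emph{Sharp regularity of $p$-harmonic functions near $p=2$}, arXiv:2612.13058.

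\bibitem{Oh2} J. Oh, \emph{The $C^{p'}$-regularity conjecture under axial symmetry}, arXiv:2612.09332.

\bibitem{Po} C.-C. Poon, \emph{Unique continuation for parabolic equations}, Comm. Partial Differential Equations 21 (1996), 521--539.

\bibitem{STU} A. Sobral, E.V. Teixeira and J.M. Urbano, \emph{Qualitative-to-quantitative regularity for degenerate equations}, arXiv:2610.13137.

\bibitem{To} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations 51 (1984), 126--150.

\bibitem{Xu} K. Xu, \emph{Infinity-harmonic functions and inverse mean curvature flow clusters}, arXiv:2607.06698.

\end{thebibliography}

\end{document}
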